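\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Classification of radial solutions to critical NLDW]{Classification of bounded global radial solutions to the energy critical nonlinear damped wave equation}
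\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $\partial_t^2u-\Delta u+\partial_tu=|u|^{4/(d-2)}u$ with $d\ge7$, bounded radial solutions are known to split into rescaled ground states. We determine the signs and the scales of these bubbles for all bounded global radial solutions with data in $H^{3/2}\times H^{1/2}$. There are $J\ge0$ outer bubbles with alternating signs, which obey the power laws of the critical heat equation. Inside them there are $K\ge0$ bubbles with a common sign, whose scales are asymptotic to multiples of $e^{-t},e^{-\rho t},e^{-\rho^2t},\dots$, where $\rho=(d-2)/(d-6)$. Conversely, every pair $(J,K)$ occurs. We also show that, if such data produce a bounded solution blowing up at a finite time $T$, then all scales are $(T-t)^{1+o(1)}$. The main tool is a scale invariant local energy decay estimate around a moving tower of bubbles.
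\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper deals with real valued radial solutions of
\begin{equation}\label{NLDW}\tag{NLDW}
\partial_t^2u-\Delta u+\partial_tu=f(u):=|u|^{\frac4{d-2}}u,\qquad (t,x)\in[0,T_+)\times\R^d .
\end{equation}
Here $T_+$ is the maximal existence time. The energy
\[
E(u,u_t)=\int\Big(\frac12u_t^2+\frac12|\nabla u|^2-\frac{d-2}{2d}|u|^{\frac{2d}{d-2}}\Big)dx
\]
has time derivative $-\|u_t\|_{L^2}^2$. The nonzero radial static solutions are the bubbles $\pm W_\la$, where
\[
W=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-D},\qquad \psi_\la:=\la^{-D}\psi(\cdot/\la),\qquad D:=\frac{d-2}2 .
\]

Linear damped waves behave like solutions of the heat equation for large times \cite{Mat,Nis}. This is called the diffusion phenomenon, and a basic question is how far it extends to large solutions of nonlinear equations. Inui \cite{Inu} proved Strichartz estimates for the linear flow and used them to solve \eqref{NLDW} in $H^1\times L^2$ for $3\le d\le5$. He showed that solutions with finite Strichartz norm tend to zero, and that solutions below the energy of $W$ with negative Nehari functional blow up. Inui and Wakasugi \cite{IW} extended the Cauchy theory to $d\ge6$. We use local existence, uniqueness, continuous dependence and the small data theory freely (see also \cite[Section 2]{GZ}).

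For large solutions, Gu and Zhao adapted the method of Jendrej and Lawrie \cite{JL} and obtained soliton resolution. We call a solution \emph{bounded} if $(u,u_t)$ is bounded in $H^1\times L^2$ on $[0,T_+)$.

\begin{theoremA}[{\cite[Theorem 1.1]{GZ}}]
Let $d\ge6$ and let $u$ be a bounded radial solution. There are $N\ge0$, signs $\iota_j$, continuous functions $\la_j(t)>0$ and $(u_0^*,u_1^*)\in\dot H^1\times L^2$ such that, as $t\to T_+$,
\begin{equation}\label{res}
\Big\|u(t)-u_0^*-\sum_{j=1}^N\iota_jW_{\la_j(t)}\Big\|_{\dot H^1}+\|u_t(t)-u_1^*\|_{L^2}+\sum_{j=2}^N\frac{\la_j(t)}{\la_{j-1}(t)}\to0 .
\end{equation}
If $T_+=\infty$, then $u_0^*=u_1^*=0$. If $T_+<\infty$, then $N\ge1$ and $\la_1(t)/(T_+-t)\to0$.
\end{theoremA}

This leaves open which numbers $N$, which signs and which scales occur. For the heat equation $\partial_tu-\Delta u=f(u)$ with $d\ge7$, the answer is due to Kim and Merle \cite{KM}: the signs alternate, and the scales follow the power laws of the towers constructed by del Pino, Musso and Wei \cite{PMW}. See \cite{CMR} for one bubble and \cite{JK,Kim} for lower dimensions. The proof in \cite{KM} uses that the dissipation controls the remainder in $L^2_t\dot H^2_x$. For \eqref{NLDW} there is no smoothing, and the damping disappears when one rescales a small bubble to unit size.

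Among hyperbolic equations, a complete description of this kind is known for the subcritical damped Klein--Gordon equation on the line \cite{CMY}, where nothing concentrates. Particular two-bubbles and towers have been constructed for undamped critical equations \cite{Jen,HK}. To our knowledge, no concentrating global solution of \eqref{NLDW} was known.

\subsection{Main results}

From now on $d\ge7$ and $r=|x|$. We set
\[
\Lambda=x\cdot\nabla+D,\qquad \Phi=\Lambda W,\qquad V=f'(W),\qquad \cL=-\Delta-V .
\]
On radial functions, the kernel of $\cL$ is spanned by $\Phi$. There is exactly one negative eigenvalue $-e_0^2$. It is simple, and its $L^2$-normalized eigenfunction $Y$ is a Schwartz function (see \cite[Section 2]{JL}). Note that $r\Phi\in L^2$ exactly when $d\ge7$.

We begin with the linear estimate. Let $G$ be the forward solution operator of $\partial_t^2-\Delta$. Functions on a time interval are extended by zero.

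\begin{proposition}[Local energy decay around a moving tower]\label{LED}
For each $N$ there are $\eps_0,C>0$ with the following property. Let $I=[t_0,T]$, and let $\la_1,\dots,\la_N\in C^1(I)$ be positive with $|\la_j'|\le\eps_0$ and $\la_{j+1}\le\eps_0\la_j$. Set $\cV=\sum_jf'(W_{\la_j})$. Then every radial $w$ with $w/r\in L^2_{t,x}(I)$ satisfies
\[
\Big\|\frac wr\Big\|_{L^2_{t,x}(I)}\le C\Big\|\frac{w-G(\cV w)}r\Big\|_{L^2_{t,x}(I)}+C\sum_{j=1}^N\sum_{\psi\in\{\Phi,Y\}}\big\|\la_j^{-2}\br{w,\psi_{\la_j}}\big\|_{L^2(I)} .
\]
\end{proposition}

We will apply this to a modulated version of $u_t$. The matching space of data is
\[
\cH:=H^{3/2}_{\rm rad}(\R^d)\times H^{1/2}_{\rm rad}(\R^d).
\]
To state the classification, put
\[
\rho=\frac{d-2}{d-6},\qquad \kappa=\frac{D\int f(W)\,dx}{\|\Phi\|_{L^2}^2},\qquad \alpha_j=\frac{\rho^{j-1}-1}2,\qquad\gamma_k=\rho^{k-1}.
\]

\begin{definition}[Explicit towers]
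Let $J,K\ge0$ be integers and let $L,\ell>0$. We set
\[
\la_j^*(t)=L_jt^{-\alpha_j}\quad(1\le j\le J),\qquad \la^*_{J+k}(t)=\ell_ke^{-\gamma_kt}\quad(1\le k\le K),
\]
where $L_1=L$, $\ell_1=\ell$ and, for $j,k\ge2$,
\[
\kappa L_j^{D-2}=\alpha_jL_{j-1}^D,\qquad \kappa\ell_k^{D-2}=\gamma_k(\gamma_k-1)\ell_{k-1}^D .
\]
Signs $\iota_1,\dots,\iota_{J+K}$ are \emph{admissible} if $\iota_1,\dots,\iota_J$ alternate and $\iota_{J+1}=\dots=\iota_{J+K}$.
\end{definition}

\begin{theorem}[Classification]\label{thm:class}
Let $d\ge7$ and let $u$ be a bounded global solution of \eqref{NLDW} with data in $\cH$. Then there are $J,K\ge0$, $L,\ell>0$ and admissible signs such that
\begin{equation}\label{asym}
\lim_{t\to\infty}\Big(\Big\|u(t)-\sum_{j=1}^{J+K}\iota_jW_{\la_j^*(t)}\Big\|_{H^1}+\|u_t(t)\|_{L^2}\Big)=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Existence]\label{thm:ex}
Let $d\ge7$ and $J,K\ge0$. Fix admissible signs, $\ell>0$ and an open interval in $(0,\infty)$. Then there is a radial solution on some interval $[t_0,\infty)$, with data in $H^\infty\times H^\infty$, which satisfies \eqref{asym} for some $L$ in the given interval.
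\end{theorem}

\begin{remark}
The towers with $K=0$ are exactly those of the heat equation \cite{KM}. Hence the diffusion phenomenon can fail for bounded global solutions, and in our class it fails only through the $K$ inner bubbles. For instance, a solution with one bubble either converges to $\pm W_L$ in $H^1$ or concentrates at the rate $\ell e^{-t}$, and both cases occur.
\end{remark}

\begin{remark}
Formally the scales solve
\[
\la_j''+\la_j'=\kappa\iota_j\iota_{j-1}\la_j^{D-1}\la_{j-1}^{-D}.
\]
The first term is negligible for $j\le J$, and the right-hand side is negligible for $j=J+1$. For $j\ge J+2$ all three terms have the same size.
\end{remark}

The method also applies to the remaining bounded solutions.

\begin{theorem}[Blow-up rate]\label{thm:bu}
Let $d\ge7$ and let $u$ be a bounded solution with data in $\cH$ and $T_+<\infty$. Then every scale in \eqref{res} satisfies $\log\la_j(t)/\log(T_+-t)\to1$ as $t\to T_+$.
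\end{theorem}

\begin{remark}
Theorem A enters Theorems \ref{thm:class} and \ref{thm:bu} only to provide the decomposition, and it is not used for Theorem \ref{thm:ex}. We make no claim for data that are merely in $H^1\times L^2$. For the undamped equation in three dimensions, data of limited regularity produce a continuum of rates \cite{KST}. We do not construct solutions as in Theorem \ref{thm:bu}. See \cite{JYZ} for a restriction on blow-up of wave maps with smooth radiation.
\end{remark}

\begin{remark}
Morawetz estimates were used to construct concentrating wave maps in \cite{RS,HK}, and local energy decay on slowly varying backgrounds is studied in \cite{MST}. Our proof of Proposition \ref{LED} combines Kato smoothing \cite{KY} with a localization of the kind used for band-dominated operators \cite{RRS}. The estimate tolerates any additional potential bounded by a small multiple of $r^{-2}$, with no regularity in time. This matters because $f$ is not $C^2$. The corrections of the scales in Section \ref{sec4} follow ideas of \cite{CMR,JL,KM}, and Section \ref{sec5} is a variant of the shooting method of \cite{CMM}.
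\end{remark}

We write $\|\cdot\|$ and $\br{\cdot,\cdot}$ for the norm and inner product of $L^2(\R^d)$. Also $\br{z}=(1+|z|^2)^{1/2}$, $x_+=\max(x,0)$, $\theta=2/D\in(0,1)$ and $M_0=\|\Phi\|^2$. Hardy's inequalities $\|h/r^s\|\ls\|h\|_{\dot H^s}$ $(0\le s\le2)$, their duals, and the radial bound $|h|\ls r^{-D}\|\nabla h\|$ are used without comment.

Proposition \ref{LED} is proved in Section \ref{sec2}. Section \ref{sec3} turns it into a space-time estimate for solutions near a tower. The three theorems are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{The local energy decay estimates}\label{sec2}

\subsection{The estimates for the free equation}

Let $I=[t_0,T]$, $b\in\{0,\frac12\}$ and $m(t)=e^{bt}$. We set $\|F\|_m^2=\int_Im\|F(t)\|^2dt$, with the absolute value in place of the norm for scalar functions. Let $P=(\partial_t+\frac12)^2-\Delta$.

\begin{lemma}[Free estimate]\label{free}
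If $Pw=F+\tilde F$ on $I$, then
\begin{multline*}
\|w/r\|_m+\sup_Im^{1/2}\|(w,w_t)\|_{H^{1/2}\times H^{-1/2}}\\
\ls m(t_0)^{1/2}\|(w,w_t)(t_0)\|_{H^{1/2}\times H^{-1/2}}+\|rF\|_m+\|\tilde F\|_m .
\end{multline*}
No symmetry is needed, and $r$ may be replaced by $\min(|x|,|x+h|)$, uniformly in $h\in\R^d$.
\end{lemma}

\begin{proof}
The function $v=e^{t/2}w$ solves $\Box v:=(\partial_t^2-\Delta)v=e^{t/2}(F+\tilde F)$. On every interval $[t_0,T']$ we have
\[
\|v/r\|_{L^2_{t,x}}+\sup\|(v,v_t)\|_{\dot H^{1/2}\times\dot H^{-1/2}}\ls\|(v,v_t)(t_0)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|r\Box v\|_{L^2_{t,x}} ,
\]
and the same holds with $1/r$ replaced by any positive function in $L^{d,\infty}$ \cite{KY,RV}. An inequality between integrals over $[t_0,T']$ which holds for all $T'$ remains true with a nonincreasing weight, here $e^{(b-1)t}$. This handles $F$ and the high frequencies of the data, apart from the norm $\|w(t)\|$.

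For that norm, for the low frequencies of the data and for $\tilde F$, we use the energy estimates in $\dot H^1\times L^2$ and $L^2\times\dot H^{-1}$. They lose at most a factor $\br{t-s}$ in Duhamel's formula. Since $\br te^{-(1-b)t/2}\in L^1\cap L^2(0,\infty)$, Young's inequality finishes the proof.
\end{proof}

\begin{lemma}[Persistence of regularity]\label{pers}
There is $\delta_0>0$ with the following property. Let $u$ solve \eqref{NLDW} on $[t_0,T)$, $T<\infty$, with data in $\cH$. Assume that $(u,u_t)$ is bounded in $H^1\times L^2$ and that $|u|^\theta\le\delta_0r^{-2}+C$ for some $C$. Then $(u,u_t,u_{tt})$ is bounded in $H^{3/2}\times H^{1/2}\times H^{-1/2}$, and
\[
u_t/r,\ \nabla u/r,\ u/r^2\in L^2_{t,x}([t_0,T)).
\]
The assumptions hold whenever $T<T_+$, and they imply $T<T_+$.
\end{lemma}

\begin{proof}
The quotient $w=(u(\cdot+h)-u)/|h|$ satisfies $|Pw|\ls(\delta_0r_h^{-2}+C+1)|w|$, where $r_h=\min(|x|,|x+h|)$. We apply Lemma \ref{free} on intervals whose length depends only on $C$, absorb the source, and let $h\to0$. Thus $(u,u_t)$ is bounded in $\cH$ and $\nabla u/r\in L^2_{t,x}$. Moreover $\|u/r^2\|\ls\|\nabla u/r\|$.

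Since $\|r^{1/2}f(u)\|\ls\|u/r^{3/2}\|$, the equation bounds $u_{tt}$ in $H^{-1/2}$. The same argument therefore applies to difference quotients in $t$, and it gives $u_t/r\in L^2_{t,x}$. By interpolation, $(u,u_t)$ has a limit in $H^1\times L^2$ at $T$, so $T<T_+$. Conversely, if $T<T_+$, the orbit is precompact in $H^1_{\rm rad}$, and approximation by bounded functions gives the assumption.
\end{proof}

\subsection{The estimate for one static bubble}

For $\operatorname{Re}k>0$, consider $\cK(k)=r^{-1}(k^2-\Delta)^{-1}r^{-1}$ on radial functions. After the substitution $h\mapsto r^{d/2}h$, it acts on $L^2(dr/r)$ with the Bessel kernel $I_D(kr_<)K_D(kr_>)$, where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. The kernel is continuous in $k$ on the closed half-plane, including $k=0$. The standard bounds
\[
|I_D(z)|\ls|z|^D\br z^{-D-\frac12}e^{\operatorname{Re}z},\qquad|K_D(z)|\ls|z|^{-D}\br z^{D-\frac12}e^{-\operatorname{Re}z}
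\]
and the monotonicity of $|z|/\br z$ give
\begin{equation}\label{bessel}
|I_D(kr_<)K_D(kr_>)|\ls(r_</r_>)^{1/2}\br{kr_<}^{-1},\qquad\operatorname{Re}k\ge0 .
\end{equation}

\begin{lemma}\label{one}
Proposition \ref{LED} holds if $N=1$ and $\la_1$ is constant.
\end{lemma}

\begin{proof}
By scaling, $\la_1=1$. Let $v=r^2V\ls\min(r^2,r^{-2})$. By \eqref{bessel}, $\cK(k)v$ is Hilbert--Schmidt, is continuous on $\operatorname{Re}k\ge0$, and tends to zero as $|k|\to\infty$.

Suppose that $h=\cK(k)vh$ with $h\in L^2$. Then $\varphi=rh$ solves $(\cL+k^2)\varphi=0$ for $r>0$, and it is a multiple of the solution which is regular at the origin. If $k=0$, it is a multiple of $\Phi$. If $\operatorname{Re}k>0$, then $\varphi=(k^2-\Delta)^{-1}V\varphi\in H^2$, so it is a multiple of $Y$. If $k=i\omega\ne0$, the formula for the kernel gives $r^{(d-1)/2}\varphi-ce^{-i\omega r}\to0$ as $r\to\infty$. Since $\varphi$ is a multiple of a real function, $c=0$. Then $\varphi=0$, because $r^{(d-1)/2}\varphi$ solves a one-dimensional Schr\"odinger equation at positive energy with a potential integrable at infinity.

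By compactness, we obtain
\[
\|h\|\ls\|(1-\cK(k)v)h\|+|\br{h,r\Phi}|+|\br{h,rY}|
\]
uniformly in $\operatorname{Re}k\ge0$. Let $P_c$ be the orthogonal projection onto $\{\Phi,Y\}^\perp$. We take $rh=(\cL+k^2)^{-1}P_cF$ with $\operatorname{Re}k>0$, and get
\[
\|r^{-1}(\cL+k^2)^{-1}P_cF\|\ls\|rP_cF\|\ls\|rF\| .
\]
By the Laplace transform and Plancherel's theorem, the forward solution of $(\partial_t^2+\cL)\tilde w=F$ satisfies $\|P_c\tilde w/r\|_{L^2_{t,x}(I)}\ls\|rF\|_{L^2_{t,x}(I)}$.

We apply this to $\tilde w=G(Vw)$, for which $F=V(w-\tilde w)$. For $\psi\in\{\Phi,Y\}$ we have $|\br{\tilde w,\psi}|\ls|\br{w,\psi}|+\|(w-\tilde w)/r\|$. The lemma follows.
\end{proof}

\subsection{Proof of the estimate for a moving tower}

The operator $\cK=r^{-1}Gr^{-1}$ is the Fourier multiplier in $t$ with symbol $\cK(i\omega)$. By \eqref{bessel} and Schur's test, it is bounded on radial functions in $L^2(\R\times\R^d)$.

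\begin{lemma}[Commutator]\label{comm}
As $\delta\to0$, the norm of $[\Theta,\cK]$ tends to zero, uniformly over functions $\Theta(t,r)$ with $|\Theta|\le4$ and $r|\nabla_{t,r}\Theta|\le\delta$.
\end{lemma}

\begin{proof}
By \eqref{bessel}, restricting the kernel of $\cK(i\omega)$ to $1/M\le r'/r\le M$ changes $\cK$ little in norm when $M$ is large. The restricted kernel is a uniformly continuous function of $\omega r$, uniformly in $r'/r$. We convolve it in the variable $\omega r$ with an approximate identity whose Fourier transform has compact support. By Schur's test this again changes the operator little. The new operator $\cK'$ connects only points with $1/M\le r'/r\le M$ and $|t-t'|\le M'r$, for some $M'$.

Divide the half-plane into the squares $[2^pq,2^p(q+1))\times[2^p,2^{p+1})$, $p,q\in\mathbb Z$. Each square is connected by $\cK'$ to at most $C(M,M')$ others, and $\Theta$ varies by at most $C(M,M')\delta$ on their union. Hence $\|[\Theta,\cK']\|\le C'(M,M')\delta$.
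\end{proof}

\begin{proof}[Proof of Proposition \ref{LED}]
Take $\chi\in C_c^\infty(-1,1)$ with $\sum_{q\in\mathbb Z}\chi(\cdot-q)^2=1$. For $a=(p,q)\in\mathbb Z^2$ and small $\delta>0$, set
\[
\chi_a(t,r)=\chi(\delta\log r-p)\,\chi(\delta e^{-(p+1)/\delta}t-q).
\]
Then $\sum_a\chi_a^2=1$, $r|\nabla_{t,r}\chi_a|\ls\delta$, and each point lies in at most four supports. On one support, $r'/r$ and $|t-t'|/r$ are bounded by $C(\delta)$.

Let $v_0=r^2\cV=\sum_jv(r/\la_j)$, and take $\eps_0$ small depending on $\delta$. Then on $\operatorname{supp}\chi_a\cap\{t\in I\}$ at most one scale is comparable to $r$, and that scale is almost constant. Thus one of the following holds on this set.
\begin{enumerate}
\item $v_0\le\delta$. We then put $v_a=0$.
\item $|\la_j/\ell_a-1|+|v_0-v_a|\le\delta$ for some $j$ and some constant $\ell_a$, where $v_a=v(r/\ell_a)$.
\end{enumerate}

Let $h=w/r$ and $h^0=h-\cK v_0h$. All norms below are taken over $t\in I$. We have
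\[
(1-\cK v_a)\chi_ah=\chi_ah^0+[\chi_a,\cK]v_0h+\cK(v_0-v_a)\chi_ah .
\]
In case (2) we apply Lemma \ref{one} to $\chi_aw$, and replace $\ell_a$ by $\la_j$ in the projections at the cost $C\delta\|\chi_ah\|_{L^2_{t,x}}$. In both cases we obtain, for small $\delta$,
\[
\|\chi_ah\|_{L^2_{t,x}}\ls\|\chi_ah^0\|_{L^2_{t,x}}+\|[\chi_a,\cK]v_0h\|_{L^2_{t,x}}+\sum_{j,\psi}\|\la_j^{-2}\br{\chi_aw,\psi_{\la_j}}\|_{L^2_t},
\]
with a constant independent of $\delta$. We square and sum over $a$.

Averaging Lemma \ref{comm} over random signs in $\Theta=\sum\pm\chi_a$ shows that the commutators contribute an arbitrarily small multiple of $\|h\|^2_{L^2_{t,x}}$. In the last term we replace $\chi_a(t,r)$ by $\chi_a(t,\la_j(t))$. The $\ell^2_a$ norm of the difference is $O(\delta|\log(r/\la_j)|)$, and $r\psi\log r\in L^2$. So the total error is $O(\delta^2)\|h\|_{L^2_{t,x}}^2$. Both errors are absorbed for small $\delta$.
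\end{proof}

\section{Solutions near a tower}\label{sec3}

\subsection{Modulation}

Fix $N\ge0$, signs $\iota_j$ and a number $\bar\la>0$. Fix also a radial $Z\in C_c^\infty(\R^d\setminus\{0\})$ with $\br{Z,\Phi}=1$ and $\br{Z,Y}=0$. Given scales $\la_j$, we write
\[
\psi_j=\iota_j\psi_{\la_j},\qquad[h,\psi]_j=\la_j^{-2}\br{h,\psi_j},\qquad U=\sum_jW_j,\qquad g=u-U .
\]
As an exception, $V_j$ means $f'(W_j)$, so that $\cV=\sum V_j$. For $2\le j\le N$ let
\[
\mu_j=\la_j/\la_{j-1},\qquad\sigma_j=\iota_j\iota_{j-1},\qquad Q_j=\kappa\mu_j^D\la_j^{-2}=\kappa\la_j^{D-2}\la_{j-1}^{-D}.
\]
For $j=1$ and $j=N+1$ we put $\mu_j=Q_j=0$ and $\sigma_j=-1$. Let $\tau_j=\mu_j+\mu_{j+1}$. For $i\ne j$ let $\mu_{ij}=\min(\la_i/\la_j,\la_j/\la_i)$, so that $\mu_{ij}\le\min(\tau_i,\tau_j)$ for ordered scales.

\begin{definition}
A solution with data in $\cH$ is \emph{$\eps$-close to a tower} on an interval if there are continuous scales on it such that
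\[
\br{g,Z_j}=0\ \text{ for all }j,\qquad\|\nabla g\|+\|u_t\|+\sum_j\mu_j\le\eps,\qquad\la_1\le\bar\la .
\]
\end{definition}

By the usual modulation lemma \cite[Section 2]{JL}, near a sum of well separated bubbles the orthogonality conditions are achieved by a unique change of the scales by factors close to $1$. These factors tend to $1$ as the distance and the $\mu_j$ tend to zero. The scales depend smoothly on $u\in H^{-1}$, so they are $C^2$ in time.

In this section $u$ is $\eps$-close to a tower and $\eps$ is small. From now on, implicit constants depend only on $d,N,\bar\la$, and \emph{$o(1)$ denotes a quantity which tends to zero uniformly as $\eps\to0$}. We define
\[
\nu_j=\la_j'/\la_j,\qquad\beta_j=-M_0^{-1}[u_t,\Phi]_j,\qquad\eta=u_t+\sum_j\beta_j\Phi_j ,
\]
so that
\begin{equation}\label{gt}
g_t=u_t+\sum_j\nu_j\Phi_j=\eta+\sum_j(\nu_j-\beta_j)\Phi_j .
\end{equation}
The remainder and its sources are measured by
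\[
n=\|\eta/r\|+\|g/r^2\|,\qquad S=\|u_t\|\Big(1+\sum_j|\beta_j|\Big)+\sum_j\tau_j^{1/8}\big(|\beta_j|+Q_{j+1}^{1/2}\big).
\]
By Lemma \ref{pers}, $n$ is locally square integrable in time.

A \emph{profile} is a smooth radial $\psi$ with $|\partial_r^k\psi|\ls_k\br r^{2-d-k}$ for all $k$. This class contains $W$ and is stable under $\Lambda$. Profiles satisfy $|\psi_j|+r^2|\Delta\psi_j|\ls|W_j|$ and
\begin{equation}\label{pair}
\begin{gathered}
[h,\psi]_j'=[h_t,\psi]_j-\nu_j[h,(\Lambda+2)\psi]_j,\\
|[h,\psi]_j|\ls\la_j^{s-1}\|h/r^s\|\qquad(0\le s\le5/4).
\end{gathered}
\end{equation}
For Schwartz functions, the last bound holds for $0\le s\le2$. For $i\ne j$, direct integration gives
\begin{equation}\label{cross}
\begin{gathered}
\int|W_iW_j|\ls\la_i\la_j\mu_{ij}^{D-1},\qquad\int r^{-2}|W_iW_j|\ls\mu_{ij}^D|\log\mu_{ij}|,\\
\int|W_iW_j|^{1+\theta/2}\ls\mu_{ij}^{D+1}|\log\mu_{ij}| .
\end{gathered}
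\end{equation}
In particular $|[\varphi_i,\psi]_j|\ls\mu_{ij}^{D-2}$ for profiles $\varphi,\psi$. Set
\[
\cI=f(U)-\sum_jf(W_j),\qquad R_{ij}=\min(|W_i|^\theta|W_j|,|W_i||W_j|^\theta).
\]
We have $|f'(x+y)-f'(x)|\ls\min(|x|^{\theta-1}|y|,|y|^\theta)$ and $r^2\min(V_i,V_j)\ls\mu_{ij}$. Hence, for $0\le s\le1$,
\begin{equation}\label{pt}
\begin{gathered}
|\cI|\ls\sum_{i\ne j}R_{ij},\qquad|f'(U+sg)-\cV|\le o(1)r^{-2},\\
|f'(U+sg)-V_j||W_j|\ls\sum_{i:\,i\ne j}R_{ij}+V_j|g| .
\end{gathered}
\end{equation}

\begin{lemma}[Interaction]\label{inter}
For $i<j$ and $0\le s\le2$,
\begin{equation}\label{R}
\|r^sR_{ij}\|\ls\la_j^{s-1}\mu_{ij}^{D/2+1/8}\ls\la_j^sS .
\end{equation}
Moreover, $[\cI,\Phi]_j=-M_0\sigma_jQ_j+O(S^2)$ for every $j$.
\end{lemma}

\begin{proof}
For \eqref{R} we scale to $\la_j=1$ and put $\mu=\mu_{ij}$, $q=D/2+1/8$. Then
\[
R_{ij}\ls\min\big(\mu^D\br r^{-4},\ \mu^2\br r^{-2D}\br{\mu r}^{-4}\big).
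\]
If $q\ge2$, a geometric mean gives $R_{ij}\ls\mu^q\br r^{-4-2(D-q)}$. If $q<2$, the second bound gives $R_{ij}\ls\mu^q\br r^{-2D-2+q}$. Since $D\ge5/2$, both are $O(\mu^q\br r^{-D-25/8})$. This proves \eqref{R}.

Next let $h=U-W_j$. Distinguishing the cases $|h|\le|W_j|$ and $|h|>|W_j|$, we find
\[
|f(W_j+h)-f(W_j)-f(h)-V_jh|\,|W_j|\ls|hW_j|^{1+\theta/2}.
\]
By \eqref{cross}, the integral of this is $O(\sum_{k\ge j}\mu_k^{D+1/2})=O(\la_j^2S^2)$. The rest of $(\cI-V_jW_{j-1})\Phi_j$ is bounded by terms $|W_k|^\theta|W_iW_j|$ with $i\notin\{j-1,j\}$.

If $i>j$, such a term has integral $O(\mu_{j+1}^{D-1})=O(\la_j^2\mu_{j+1}Q_{j+1})$, because $|W_k|^\theta\ls r^{-2}$. If $i\le j-2$, we use $|W_iW_j|\ls\mu_{ij}^Dr^{2-d}$ and $\int|W_k|^\theta r^{2-d}\ls1$, and get $O(\la_j^2\mu_{j-1}^DQ_j)$. Both bounds are $O(\la_j^2S^2)$. Finally, for $j\ge2$,
\[
\br{V_jW_{j-1},\Phi_j}=\sigma_j\mu_j^D\int V\Phi\,W(\mu_jx)\,dx=\sigma_j\mu_j^D\Big(-D\int f(W)+O(\mu_j)\Big).\qedhere
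\]
\end{proof}

\begin{lemma}[Modulation equations]\label{mod}
Let $X_j=\sum_{i\ne j}\mu_{ij}^{D-2}|\nu_i|$. Then
\begin{gather}
\|g_t\|+\|\eta\|+\sum_j\la_j(|\nu_j|+|\beta_j|)\ls\|u_t\|,\qquad\|g_t/r\|+\sum_j|\nu_j-\beta_j|\ls n,\label{m1}\\
\nu_j=\beta_j+M_0^{-1}[g_t,\Phi]_j+O(X_j),\label{m2}\\
\beta_j'+\beta_j+\beta_j^2=\sigma_jQ_j+M_0^{-1}\beta_j[g_t,\Lambda\Phi]_j+O(n^2+S^2).\label{m3}
\end{gather}
Furthermore,
\begin{gather}
\eta_t+\eta=\Delta g+\cV g+F_0,\qquad\eta_{tt}+\eta_t=\Delta\eta+\cV\eta+F_1,\label{m4}\\
\|F_0\|+\|rF_1\|\ls S+o(1)n,\qquad\|rF_0\|\ls S+n+o(1)\|\nabla g\|.\label{m5}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} The orthogonality gives $[g_t,Z]_j=\nu_j[g,(\Lambda+2)Z]_j$. By \eqref{gt} and \eqref{cross}, this is a linear system for $(\la_j\nu_j)$ with matrix $1+o(1)$ and right-hand side $O(\|u_t\|)$. It is also such a system for $(\nu_j-\beta_j)$, with right-hand side $O(\|\eta/r\|+|\la_j'|\|g/r^2\|)$. This proves \eqref{m1}. Pairing \eqref{gt} with $\Phi_j$ gives \eqref{m2}.

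\textbf{Step 2.} The equation reads
\begin{equation}\label{utt}
u_{tt}+u_t=\Delta g+f(u)-f(U)+\cI .
\end{equation}
Since $\Delta\Phi_j=-V_j\Phi_j$, we get
\[
M_0(\beta_j'+\beta_j)=-[\cI,\Phi]_j-[f(u)-f(U)-V_jg,\Phi]_j+\nu_j[u_t,(\Lambda+2)\Phi]_j .
\]
By \eqref{pt}, \eqref{R} and $V_j\ls\min(\la_j^2r^{-4},\la_jr^{-3})$, the middle term is both $O(nS+n^2)$ and $o(1)n/\la_j$. The second bound yields
\begin{equation}\label{bp}
\la_j|\beta_j'+\beta_j|\ls\|\cI\|+o(1)n+|\nu_j|\|u_t\|\ls S+o(1)n .
\end{equation}
Since $\Lambda+1$ is antisymmetric, $\br{\Phi,(\Lambda+2)\Phi}=M_0$. So the last term equals
\[
\nu_j[g_t,(\Lambda+2)\Phi]_j-M_0\nu_j^2+O(|\nu_j|X_j)=-M_0\beta_j^2+\beta_j[g_t,\Lambda\Phi]_j+O(n^2+S^2).
\]
Here we used \eqref{m1}, \eqref{m2} and $\mu_{ij}^{D-2}\le(\tau_i\tau_j)^{1/8}$. With Lemma \ref{inter} this proves \eqref{m3}. The bounds on
\[
F_0=f(u)-f(U)-\cV g+\cI+\sum_j\big((\beta_j'+\beta_j)\Phi_j-\beta_j\nu_j(\Lambda\Phi)_j\big)
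\]
follow from \eqref{pt}, \eqref{R}, \eqref{m1} and \eqref{bp}.

\textbf{Step 3.} We differentiate \eqref{NLDW} in $t$ in the sense of distributions, and obtain
\[
F_1=(f'(u)-\cV)\eta-\sum_j\beta_j(f'(u)-V_j)\Phi_j+\sum_j(\partial_t^2+\partial_t)(\beta_j\Phi_j).
\]
By \eqref{pt} and \eqref{R},
\begin{equation}\label{fp}
\|r(f'(u)-V_j)\Phi_j\|\ls\min\big(\la_j(S+n),o(1)\big).
\end{equation}
Thus the first two terms of $F_1$ obey \eqref{m5}.

By \eqref{utt}, $|\br{u_{tt},\psi_j}|\ls\la_j(S+n)$ for every profile $\psi$. Differentiating $\br{g,Z_j}=0$ twice gives a system for $(\la_j\nu_j')$ with matrix $1+o(1)$. Its right-hand side is bounded by $\la_j^{-1}|\br{u_{tt},Z_j}|+\|u_t\|\sum_i|\nu_i|$, up to a constant. Together with \eqref{bp}, this gives
\begin{equation}\label{second}
\la_j\big(|\nu_j'|+\nu_j^2+|\nu_j|+|\beta_j'|\big)\ls S+n .
\end{equation}
Since $\|r\psi_j\|\ls\la_j^2$, \eqref{m1} and \eqref{second} control all of the third term except $(\beta_j''+\beta_j')\Phi_j$. For this part, the equation for $u_t$ gives
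\begin{multline*}
-M_0\la_j^2(\beta_j''+\beta_j')=\br{u_t,(f'(u)-V_j)\Phi_j}-2\nu_j\br{u_{tt},((\Lambda+2)\Phi)_j}\\
+\la_j^2\br{u_t,(\partial_t^2+\partial_t)(\la_j^{-2}\Phi_j)} .
\end{multline*}
The last two terms are $O(\|u_t\|(S+n))$. In the first we insert $u_t=\eta-\sum\beta_i\Phi_i$. We use \eqref{fp} for $\eta$ and for $i=j$, and $|f'(u)-V_j|\ls r^{-2}$ with \eqref{cross} for $i\ne j$. The result is $O(S)+o(1)n$.
\end{proof}

\subsection{The space-time estimate}

The unstable components are
\[
a_j=[g,Y]_j,\qquad A_j=[\eta,Y]_j,\qquad B_j=a_jA_j+\tfrac12a_j^2\ge-\tfrac12A_j^2 .
\]
For $I=[t_0,T]$ and $m=e^{bt}$ as in Section \ref{sec2}, let
\[
\cD^2=m(t_0)\big(\|(\eta,\eta_t)(t_0)\|_{H^{1/2}\times H^{-1/2}}^2+\|g(t_0)/r^{3/2}\|^2+\|g(t_0)\|^2\big).
\]
This is finite by Lemma \ref{pers}.

\begin{proposition}\label{main}
We have $a_j'=A_j+o(1)n$ and
\begin{gather}
\|A_j\|_m^2+\|a_j/\la_j\|_m^2\ls\big((mB_j)(T)-(mB_j)(t_0)\big)_++\|S\|_m^2+o(1)\|n\|_m^2,\label{P1}\\
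\|n\|_m^2\ls\cD^2+\|S\|_m^2+b\|\nabla g\|_m^2+m(T)\sum_jB_j(T)_+ .\label{P2}
\end{gather}
If $b=0$, the right-hand side of \eqref{P2} also bounds $\int_I\|\nabla g\|^2dt+\sup_I\|g\|^2$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} If $\psi$ is a Schwartz function, then $\|r^2(\cV-V_j)\psi_j\|=o(1)\la_j$. So \eqref{pair} and Lemma \ref{mod} give
\begin{equation}\label{test}
\begin{gathered}
[g,\psi]_j'=[g_t,\psi]_j+o(1)n,\\
[\eta,\psi]_j'+[\eta,\psi]_j=-\la_j^{-2}[g,\cL\psi]_j+\la_j^{-1}O(S+o(1)n).
\end{gathered}
\end{equation}
Take $\psi=Y$. Since $\br{\Phi,Y}=0$, we obtain $a_j'=A_j+o(1)n$ and
\[
B_j'\ge\tfrac12\big(A_j^2+e_0^2a_j^2/\la_j^2\big)-CS^2-o(1)n^2 .
\]
As $bB_j\ge-A_j^2/4$, integrating $(mB_j)'$ proves \eqref{P1}.

\textbf{Step 2.} Let $\eta^0$ solve $P\eta^0=F_1+\eta/4$ with the data of $\eta$ at $t_0$. Then $w=e^{t/2}\eta$ satisfies $w-G(\cV w)=e^{t/2}\eta^0$. We apply Proposition \ref{LED} on all intervals $[t_0,T']$, insert the weight $e^{(b-1)t}$, and estimate $\eta^0$ by Lemma \ref{free}.

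The projections on $\Phi_j$ are $[\eta,\Phi]_j=\sum_{i\ne j}\beta_i[\Phi_i,\Phi]_j=O(S)$. Those on $Y_j$ are bounded by \eqref{P1}, where $-B_j\le|a_jA_j|\ls\|g/r^{3/2}\|\|\eta/r^{1/2}\|$ at $t_0$. This bounds $\|\eta/r\|_m$. Applying Lemma \ref{free} once more, now to $\eta$, we get
\begin{equation}\label{eta}
\|\eta/r\|_m+\sup_Im^{1/2}\|\eta\|_{H^{1/2}}\ls H_0,
\end{equation}
where $H_0^2=\cD^2+\|S\|_m^2+m(T)\sum B_j(T)_++o(1)\|n\|_m^2$.

\textbf{Step 3.} Put $H_1^2=\cD^2+\|n\|_m^2+b\|\nabla g\|_m^2$. Differentiating $m\|g/r^{3/2}\|^2$ shows that this quantity is $O(H_1^2)$ on $I$. We multiply the first equation of \eqref{m4} by $mg/r^2$, which is justified by Lemma \ref{pers} after regularizing the weight. We have
\[
-\br{\Delta g,g/r^2}=\|\nabla g/r\|^2+(d-4)\|g/r^2\|^2 ,
\]
and the boundary terms are bounded by $m\|\eta/r^{1/2}\|\|g/r^{3/2}\|$. Hence
\begin{equation}\label{g}
\|\nabla g/r\|_m^2+\|g/r^2\|_m^2\ls H_0H_1+\sum_j\|V_j^{1/2}g/r\|_m^2 .
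\end{equation}

For each $\delta>0$ there are finitely many radial $\psi^k\in C_c^\infty(\R^d\setminus\{0\})$ such that
\begin{equation}\label{stat}
\|V^{1/2}h/r\|^2\le\delta\big(\|\nabla h/r\|^2+\|h/r^2\|^2\big)+\sum_k\br{h,\cL\psi^k}^2
\end{equation}
for all radial $h$ with $\br{h,Z}=0$. Suppose not. We use larger and larger multiples of more and more elements of a dense sequence of test functions, and normalize the left-hand side to be $1$. Since $r^2V$ vanishes at $0$ and $\infty$, Rellich's theorem gives a weak limit $h\ne0$. It satisfies $h/r^2\in L^2$, $\br{h,Z}=0$ and $\cL h=0$ for $r>0$. Then $h$ is a multiple of $\Phi$, which contradicts $\br{Z,\Phi}=1$.

We fix $\delta$ small and insert \eqref{stat}, rescaled, into \eqref{g}. It remains to bound $\la_j^{-1}[g,\cL\psi]_j$ for $\psi=\psi^k$. By \eqref{test} and \eqref{pair},
\[
\big(m[g,\cL\psi]_j[\eta,\psi]_j\big)'=-m\la_j^{-2}[g,\cL\psi]_j^2+mn\,O\big(\|\eta/r\|+S+o(1)n\big).
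\]
The boundary terms are as before, so $\|\la_j^{-1}[g,\cL\psi]_j\|_m^2\ls H_0H_1$. Altogether $\|n\|_m^2\ls H_0^2+H_0H_1$, and \eqref{P2} follows for small $\eps$.

\textbf{Step 4.} By \eqref{gt}, Lemma \ref{mod} and $\int\cV g^2\ls n^2$,
\begin{align*}
\big(\br{\eta,g}+\tfrac12\|g\|^2\big)'&=\br{\eta,g_t}+\br{\Delta g+\cV g+F_0+g_t-\eta,g}\\
&\le-\tfrac12\|\nabla g\|^2+C(n^2+S^2).
\end{align*}
With \eqref{eta} and \eqref{P2}, this proves the last assertion.
\end{proof}

\section{Classification of bounded global solutions}\label{sec4}

\subsection{The limits of the logarithmic velocities}

A priori we have no bound on $\beta_j$, $Q_j$ or $B_j(T)$. The next lemma leads to a Riccati inequality, which shows that these quantities cannot be large on average unless the solution blows up. Set
\[
h^2=n^2+\sum_j(\beta_j^2+Q_j).
\]

\begin{lemma}\label{ric}
Let $u$ be $\eps$-close to a tower on $[t_0,T_+)$. There is $C_0$, depending on $u$ and $t_0$, such that on every $I=[t_0,T]$ with $T<T_+$,
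\begin{gather}
\|h\|_m^2\ls C_0+\|1\|_m^2+m(T)(1+h(T)),\label{r1}\\
\|n\|_m^2+\|S\|_m^2\ls C_0+o(1)\big(\|h\|_m^2+\|1\|_m^2+m(T)(1+h(T))\big).\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
Since $S+\|\nabla g\|+|B_j|\le o(1)(1+h)$, \eqref{r2} follows from \eqref{P2}. Let $y_j=Q_j^{1/2}$, $k=(D-2)/2$ and $\beta_0=0$. By Lemma \ref{mod},
\begin{gather*}
\beta_j'=-\beta_j^2+\sigma_jy_j^2+O\big(|\beta_j|(1+n)+n^2+S^2\big),\\
y_j'=k\beta_jy_j+O\big(y_j(|\beta_{j-1}|+n)\big).
\end{gather*}
The leading system $\beta'=-\beta^2+\sigma y^2$, $y'=k\beta y$ has a Lipschitz function $\Psi^\sigma$, homogeneous of degree one, whose derivative along the flow is at most $-c(\beta^2+y^2)$. For $\sigma=-1$ we take $\Psi^-=\beta$. For $\sigma=1$ we put $q=(2/D)^{1/2}$ and
\[
\Psi^+=\operatorname{sgn}(\beta)(|\beta|-qy)_+-\beta/2 .
\]
Since $1/q-q=qk$, the derivative of $\Psi^+$ is
\[
-(|\beta|-qy)_+(|\beta|+y/q)-\tfrac12(y^2-\beta^2).
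\]
This is negative if $|\beta|<y$. If $|\beta|\ge y$ and $\beta\ne0$, it equals $-\frac12(\beta^2-y^2)-qk|\beta|y<0$.

For small fixed $\delta$, the function $\Psi=\sum_j\delta^j\Psi^{\sigma_j}(\beta_j,y_j)$ therefore satisfies
\[
\Psi'+b\Psi\le-c\sum_j(\beta_j^2+Q_j)+C(1+n^2+S^2)\quad\text{a.e.},\qquad|\Psi|\ls h .
\]
We integrate against $m$, use \eqref{r2} and absorb $o(1)\|h\|_m^2$. This gives \eqref{r1}.
\end{proof}

We call a function $e$ \emph{negligible} if $\sup_{0\le s\le1}|\int_t^{t+s}e|\to0$ as $t\to\infty$.

\begin{lemma}[The limiting system]\label{ode}
Let $\sigma=\pm1$ and $\gamma\in\{0\}\cup[1,\infty)$. Let $\beta$ and $Q\ge0$ be bounded and satisfy, with negligible $e$ and $\tilde e$,
\[
\beta'=-\beta-\beta^2+\sigma Q+e,\qquad Q'=\big((D-2)(\beta+\gamma)+\tilde e\big)Q .
\]
\begin{enumerate}
\item If $\gamma\in\{0,1\}$, then $Q\to0$, and $\beta$ tends to $0$ or to $-1$.
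\item If $\gamma>1$ and $Q>0$, then $\sigma=1$, $\beta\to-\gamma$ and $Q\to Q^*:=\gamma(\gamma-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along any sequence of times tending to infinity, a subsequence of the translates of $(\beta,Q)$ converges locally uniformly. The limit is a bounded solution on $\R$ of the system with $e=\tilde e=0$.

Suppose that $\bar Q=\limsup Q>0$. Some limit has the maximum $Q(0)=\bar Q$. For it, $\beta(0)=-\gamma$ and $\beta'(0)=\sigma\bar Q-\gamma(\gamma-1)\le0$. If $\sigma=1$, this gives $\bar Q\le\gamma(\gamma-1)$. If $\sigma=-1$, every limit satisfies $\beta'\le-\beta-\beta^2$, so $-1\le\beta\le0$ by boundedness. This is incompatible with $\beta(0)=-\gamma$ and $\beta'(0)<0$. Hence $Q\to0$ unless $\sigma=1$ and $\gamma>1$.

If $Q\to0$, then for large times $\beta$ can cross a compact interval avoiding $0$ and $-1$ in only one direction. So $\beta$ converges, and the limit is $0$ or $-1$. This proves (1). In case (2) it would force $\log Q\to+\infty$, so $\sigma=1$ in that case.

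In case (2), every limit now satisfies $\beta'\le Q^*-\beta-\beta^2=-(\beta+\gamma)(\beta+1-\gamma)$. By boundedness, $\beta\ge-\gamma$, and at a point where $\beta=-\gamma$ we must have $Q=Q^*$. Hence for each $\delta>0$ there is $c>0$ such that the original pair satisfies $\beta+\gamma\ge c$ at all large times with $Q\le Q^*-\delta$. It follows that $\liminf Q\ge Q^*-\delta$. Thus $Q\to Q^*$, and every limit has $\beta=-\gamma$.
\end{proof}

For $0\le J\le N$ we set
\[
\beta_j^*=Q_j^*=0\quad(j\le J),\qquad\beta_{J+k}^*=-\gamma_k,\quad Q_{J+k}^*=\gamma_k(\gamma_k-1).
\]

\begin{proposition}\label{lim}
Let $u$ be as in Theorem \ref{thm:class}. There is $J$ such that
\[
\beta_j\to\beta_j^*,\qquad Q_j\to Q_j^*,\qquad t^{-1}\log\la_j\to\beta_j^*
\]
for all $j$, and $\sigma_j=1$ for $J+2\le j\le N$.
\end{proposition}

\begin{proof}
We modulate the scales in \eqref{res}. For large $t$ we have $\|u\|_{L^2(r<\la_1)}\gtrsim\la_1$, so $\la_1$ is bounded. Thus, for every $\eps$, the solution is $\eps$-close to a tower on some $[t_0,\infty)$.

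Take $b=1/2$ and $H(T)=\|h\|_m^2/m(T)$. Then $H'=h^2-H/2$. By \eqref{r1}, $H\le C_1(1+h)$ for large $T$, where $C_1$ does not depend on $\eps$. So $H'\ge cH^2$ whenever $H$ exceeds a constant $C_2$, which is also independent of $\eps$. Since $H$ is finite for all times, $H\le C_2$ for large $T$.

Now we divide \eqref{r2} by $m(T)$ and average over $T\in[t+1,t+2]$. Since $\eps$ is arbitrary, we obtain
\[
\limsup_{t\to\infty}\int_t^{t+1}h^2\ls1,\qquad\lim_{t\to\infty}\int_t^{t+1}(n^2+S^2)=0 .
\]
By Lemma \ref{mod}, $\beta_j'+\beta_j+\beta_j^2-\sigma_jQ_j$ and $\nu_j-\beta_j$ are negligible. Also
\[
(\log Q_j)'=(D-2)(\nu_j-\rho\nu_{j-1})\qquad(j\ge2).
\]
So $\beta_j$ and $\log Q_j$ have uniformly bounded variation on unit intervals, and $\beta_j,Q_j$ are bounded. We apply Lemma \ref{ode} for $j=1,2,\dots$ in turn, with $\gamma=0$ for $j=1$ and $\gamma=-\rho\lim\beta_{j-1}$ afterwards. The number $J$ counts the limits equal to $0$.
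\end{proof}

\subsection{Integrability of the errors}

Let $c_0=\frac12\min(\frac12,\rho-1)$. In this subsection $u$ is $\eps$-close to a tower on $I=[t_0,T]$, $b=0$, and $\sigma_j=1$ for $J+2\le j\le N$. We assume on $I$ that
\begin{equation}\label{H}
|\beta_j-\beta_j^*|+|Q_j-Q_j^*|\le\eps\ \ (j\le N),\qquad\la_j+\tau_j+Q_{J+1}\le e^{-c_0t}\ \ (j>J).
\end{equation}
With $c=c_0/4$ and $\delta_1=1/(4D-8)\le1/2$, we define
\begin{gather*}
p^2=\sum_{j\le J}(\beta_j^2+Q_j^{1+\delta_1}),\qquad\cE=n^2+\|\nabla g\|^2+\|u_t\|^2+p^2+e^{-ct},\\
\Xi=\int_I\|u_t\|^2+e^{-ct_0}+\sum_{j\le J}\big(\beta_j(t_0)^2+\sup_IQ_j^{\delta_1}\big).
\end{gather*}
The corrected parameters are
\begin{align*}
x_j&=\log\la_j-M_0^{-1}[g,\Phi]_j+\mathbf 1_{j\le J}\,\beta_j,\\
\zeta_j&=\beta_j\big(1-M_0^{-1}[g,\Lambda\Phi]_j\big)-\beta_j^*&&(j>J),\\
\xi_j&=\log(\kappa/Q_j^*)+(D-2)x_j-Dx_{j-1}&&(j>J+1).
\end{align*}

\begin{lemma}\label{trap}
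We have
\begin{gather}
x_j'=\sigma_jQ_j+O(\cE)\ \ (j\le J),\qquad x_j'=\beta_j^*+\zeta_j+O(\cE)\ \ (j>J),\label{t1}\\
\int_I(S^2+p^2)+\sum_{j\le J}\sup_I\beta_j^2\ls\Xi+o(1)\int_I\cE,\label{t2}\\
\int_I\cE+\sup_I\|g\|^2\ls\Xi+\cD^2+\sum_jB_j(T)_+,\label{t3}\\
\sum_{j>J}\|\zeta_j\|_{L^1\cap L^\infty(I)}\ls\int_I\cE+\sum_{j>J}|\zeta_j(T)|+\sum_{j>J+1}|\xi_j(t_0)| .\label{t4}
\end{gather}
\end{lemma}

\begin{proof}
Since $\la_1\le\bar\la$, we have $\mu_j^{D-2}\ls Q_j$, and so $\mu_j^{1/4}\ls Q_j^{\delta_1}$. With \eqref{H} this gives
\[
S^2\ls\|u_t\|^2+p^2+e^{-ct},\qquad X_j\ls\cE .
\]
For a profile $\psi$ we have $|[g,\psi]_j|\ls\|\nabla g\|$. If $j>J$, then \eqref{pair} with $s=5/4$ also gives
\begin{equation}\label{gsm}
|[g,\psi]_j|\ls e^{-ct}(1+n)\ls\cE .
\end{equation}
Thus $\nu_j[g,\psi]_j=O(\cE)$ for all $j$. For $j\le J$, \eqref{m3} reads $\beta_j'+\beta_j=\sigma_jQ_j+O(\cE)$. Now \eqref{t1} follows from \eqref{pair} and \eqref{m2}.

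For $j\le J$ we deduce $(\beta_j^2)'+\beta_j^2\le Q_j^2+o(1)\cE$. For $2\le j\le J$, the function $\tilde Q_j=\kappa e^{(D-2)x_j-Dx_{j-1}}=(1+o(1))Q_j$ satisfies
\[
(\tilde Q_j^{\delta_1})'=\delta_1\tilde Q_j^{\delta_1}\big((D-2)\sigma_jQ_j-D\sigma_{j-1}Q_{j-1}+O(\cE)\big).
\]
Integration and Young's inequality give
\[
\int_IQ_j^{1+\delta_1}\ls\sup_IQ_j^{\delta_1}+\int_IQ_{j-1}^{1+\delta_1}+o(1)\int_I\cE .
\]
Since $Q_1=0$, induction proves \eqref{t2}. Proposition \ref{main} then gives \eqref{t3}.

Let $j>J$ and $\gamma=-\beta_j^*$. The correction in $\zeta_j$ cancels the term of \eqref{m3} which is linear in $g_t$. Using \eqref{gsm} and $|\beta_j'|\ls1+n^2$, we get $\zeta_{J+1}'=\zeta_{J+1}-\zeta_{J+1}^2+O(\cE)$. Integrating backward from $T$ bounds $\zeta_{J+1}$. For $j>J+1$ we get in the same way
\begin{gather*}
\xi_j'=(D-2)\zeta_j+O(|\zeta_{j-1}|+\cE),\\
\zeta_j'=(2\gamma-1)\zeta_j+Q_j^*\xi_j+o(1)(|\zeta_j|+|\xi_j|)+O(\cE).
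\end{gather*}
The linear part has eigenvalues $\omega_-<0<\omega_+$ with $\omega_++\omega_-=2\gamma-1>0$. The functions $v_\pm=(D-2)\zeta_j-\omega_\mp\xi_j$ solve $v_\pm'=\omega_\pm v_\pm$ up to the displayed errors. At the end points,
\[
|v_-(t_0)|\le|v_+(t_0)|+C|\xi_j(t_0)|,\qquad|v_+(T)|\le\frac{|\omega_-|}{\omega_+}|v_-(T)|+C|\zeta_j(T)| .
\]
We integrate $v_-$ forward and $v_+$ backward. Since $|\omega_-|<\omega_+$, the $L^1\cap L^\infty$ norms of $v_\pm$ are bounded by a constant times $|\xi_j(t_0)|+|\zeta_j(T)|$ plus the $L^1$ norms of the errors. We absorb the $o(1)$ term, and induction on $j$ proves \eqref{t4}.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Proposition \ref{lim}, \eqref{H} holds on some $[t_0,\infty)$. The energy is bounded below, so $\int^\infty\|u_t\|^2<\infty$. The proof of that proposition provides times $T\to\infty$ with $n(T)\le1$, and at these times $B_j(T)\ls1$. Hence \eqref{t3} and \eqref{t4} show that $\cE$ and the $\zeta_j$ are integrable on $[t_0,\infty)$. Note also that $x_j-\log\la_j\to0$. Below, $\sim$ means that the quotient tends to $1$.

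For $j=J+k$, \eqref{t1} shows that $\la_je^{\gamma_kt}$ has a positive limit $\ell_k$. The recursion for $\ell_k$ is the statement $Q_j\to Q_j^*$.

If $J\ge1$, then $\la_1\to L>0$ by \eqref{t1}. For $2\le j\le J$, set $\tilde x_j=x_j+\int_t^\infty(x_j'-\sigma_jQ_j)$. Then $e^{\tilde x_j}\sim\la_j$ and
\[
\big(e^{-(D-2)\tilde x_j}\big)'\sim-(D-2)\sigma_j\kappa\la_{j-1}^{-D}.
\]
Since $\la_j\to0$, we must have $\sigma_j=-1$. Since $(D-2)\alpha_j=D\alpha_{j-1}+1$, integration and induction give $\la_j\sim L_jt^{-\alpha_j}$. Thus the signs are admissible and $\|W_{\la_j}-W_{\la_j^*}\|_{H^1}\to0$ for all $j$.

It remains to show that $\|g\|\to0$. Let $v=g+\eta$. By \eqref{gt} and Lemma \ref{mod}, $\|v_t\|_{\dot H^{-1}}^2\ls\cE$. Let $\Pi_s$ be the projection to frequencies at most $s\le1$. Then $\|\nabla\Pi_sv\|^2\ls\cE$, so $|(\|\Pi_sv\|^2)'|\ls\cE$ uniformly in $s$. Also $\|(1-\Pi_s)v\|\to0$. Therefore
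\[
\limsup_{t\to\infty}\|v(t)\|^2\le\|\Pi_sv(t_1)\|^2+C\int_{t_1}^\infty\cE .
\]
We let $s\to0$ and then $t_1\to\infty$. Since $\|\eta\|\to0$, this proves \eqref{asym}.
\end{proof}

\section{Existence of the towers}\label{sec5}

We use the expansion
\begin{equation}\label{en}
E(u,u_t)=NE(W,0)+\tfrac12\|u_t\|^2+\tfrac12\br{(-\Delta-\cV)g,g}+o(1)\|\nabla g\|^2+O\Big(\sum_j\mu_j\Big),
\end{equation}
which follows from \eqref{cross}--\eqref{R}. We also use the standard coercivity estimate under the orthogonality conditions \cite[Section 2]{JL}:
\begin{equation}\label{co}
\br{(-\Delta-\cV)g,g}\ge C^{-1}\|\nabla g\|^2-C\sum_ja_j^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\textbf{Step 1. The data.} We may assume $N=J+K\ge1$. Take $L$ in the given interval and $\bar\la=2L+1$. Approximating $Y$ in $H^1$, choose a radial $\tilde Y\in C_c^\infty(\R^d\setminus\{0\})$ with
\[
\br{\tilde Y,Z}=0,\qquad\br{\tilde Y,Y}=1,\qquad\br{\cL\tilde Y,\tilde Y}<0 .
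\]
For large $t_0$ and $(s,z)\in\R^N\times\R^K$, we take $\la_j(t_0)=\la_j^*(t_0)$ and
\[
u(t_0)=\sum_j(W_j+s_j\tilde Y_j),\qquad u_t(t_0)=-\sum_{j>J}(\beta_j^*+z_j)\Phi_j .
\]
The supports of $\tilde Y_i$ and $Z_j$ are disjoint for $i\ne j$, so the orthogonality conditions hold at $t_0$.

Fix $\eps$ small and $\eps'\ll\eps$. Let $O_T$ be the set of $(s,z)$ for which the solution and its modulated scales exist on $[t_0,T]$ and satisfy there
\[
\Theta(t):=\|g\|_{H^1}+\|u_t\|+\sum_j\big(|\log(\la_j/\la_j^*)|+|\beta_j-\beta_j^*|\big)<\eps' .
\]
For large $t_0$, such solutions are $\eps$-close to a tower and satisfy \eqref{H}. The sets $O_T$ are uniformly bounded. By continuous dependence, $\{(T,s,z):(s,z)\in O_T\}$ is open in $[t_0,\infty)\times\R^{N+K}$. On it we consider the continuous map
\[
\Gamma_T(s,z)=\big((a_j(T))_{j\le N},\,(\beta_j(T)-\beta_j^*)_{j>J}\big).
\]
We write $\varpi$ for any quantity which tends to zero as $t_0\to\infty$ with $\eps$ fixed, uniformly in $T,s,z$.

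\textbf{Step 2. At a zero of $\Gamma_T$ we have $\sup\Theta=\varpi$.} The $\tilde Y_j$ have disjoint supports and $\cV\ge V_j$. So \eqref{en} gives $E\le NE(W,0)+\varpi$ at $t_0$. By the energy identity, \eqref{en} and \eqref{co},
\begin{equation}\label{e1}
\|\nabla g(t)\|^2+\|u_t(t)\|^2+\int_{t_0}^t\|u_t\|^2\ls\varpi+\sum_ja_j(t)^2 .
\end{equation}
Taking $t=T$ gives $\int_I\|u_t\|^2=\varpi$. For $j\le J$ we have $Q_j\ls1/t$, and $\beta_j(t_0)=\varpi$ by \eqref{cross}. Thus $\Xi=\varpi$.

By \eqref{cross} again, $\eta(t_0)$ is a combination of the $\Phi_j$ with coefficients $\varpi$. Hence $B_j(t_0)\ge-\frac12A_j(t_0)^2=-\varpi$, while $B_j(T)=0$. We integrate $(a_j^2/\la_j)'$ backward from $T$ and use \eqref{P1} and \eqref{t2}. This gives
\begin{equation}\label{e2}
\sup_I\frac{a_j^2}{\la_j}\ls\int_I\Big(A_j^2+\frac{a_j^2}{\la_j^2}+o(1)n^2\Big)\le\varpi+o(1)\int_I\cE .
\end{equation}
Since $|[\tilde Y_i,Y]_j|\ls\mu_{ij}^D$ for $i\ne j$, the same bound holds for $\Sigma:=\sum_js_j^2/\la_j(t_0)$.

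We claim that $\cD^2\ls\Sigma+\varpi$. Only $\eta_t(t_0)$ requires an argument. At $t_0$ we have $\|u_t/r\|\ls1$, so the system $[g_t,Z]_j=\nu_j[g,(\Lambda+2)Z]_j$ gives $\nu_j=O(1)$. Hence, up to an error $\varpi$ in $L^2$,
\[
\eta_t=u_{tt}-M_0^{-1}\sum_j[u_{tt},\Phi]_j\Phi_j .
\]
By \eqref{utt}, $u_{tt}$ is the sum of $\cI-u_t$ and $F=\Delta g+f(u)-f(U)$. The first is $\varpi$ in $L^2$ by \eqref{R}, and $\|r^{1/2}F\|^2\ls\Sigma$. The maps $h\mapsto[h,\Phi]_j\Phi_j$ are uniformly bounded on $L^2$ and on $r^{-1/2}L^2$, and both spaces embed in $H^{-1/2}$. This proves the claim.

Now \eqref{t3} gives $\int_I\cE+\sup\|g\|^2=\varpi$. By \eqref{e2}, \eqref{e1} and \eqref{t2}, the quantities $\|\nabla g\|$, $\|u_t\|$ and $\beta_j$ $(j\le J)$ are $\varpi$ on $I$. It follows that $x_j-\log\la_j$, $\zeta_j(T)$ and $\xi_j(t_0)$ are $\varpi$. For $j>J$, \eqref{t4} and \eqref{t1} then give $|\beta_j-\beta_j^*|+|\log(\la_j/\la_j^*)|=\varpi$.

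For $j\le J$, \eqref{t1} gives $\tilde x_j:=\log\la_j^*(t_0)-\int_{t_0}^tQ_j=\log\la_j+\varpi$. This settles $j=1$. For $j\ge2$,
\[
\big(e^{-(D-2)\tilde x_j}\big)'=(1+\varpi)(D-2)\kappa\la_{j-1}^{-D},\qquad\big((\la_j^*)^{2-D}\big)'=(D-2)\kappa(\la_{j-1}^*)^{-D}.
\]
By induction, $\log(\la_j/\la_j^*)=\varpi$. We fix $t_0$ so large that $\Theta\le\eps'/2$ at all zeros.

\textbf{Step 3. The degree.} For each $T_1$, the set of zeros $(T,s,z)$ with $T\le T_1$ is compact. Indeed, consider a limit of zeros. By continuous dependence, the corresponding solution satisfies $\Theta\le\eps'/2$ on $[t_0,\min(T,T_+))$. Its scales are bounded below there, so Lemma \ref{pers} applies and gives $T<T_+$. Thus the limit is again a zero in $O_T$.

By homotopy invariance, the Brouwer degree $\deg(\Gamma_T,O_T,0)$ does not depend on $T$. The map $\Gamma_{t_0}$ is affine, its linear part is $1+\varpi$, and $\Gamma_{t_0}(0)=\varpi$. So the degree is $1$, and $\Gamma_T$ has a zero for every $T$. Letting $T\to\infty$ along a subsequence, we obtain a global solution with $\Theta\le\eps'/2$. By Fatou's lemma it satisfies $\int^\infty\cE<\infty$.

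\textbf{Step 4. Conclusion.} Since $a_j^2+(a_j')^2\ls\cE$, we have $a_j\to0$. Along a sequence of times $\|\nabla g\|+\|u_t\|\to0$, so the energy decreases to $NE(W,0)$. By \eqref{en} and \eqref{co}, \eqref{res} holds. The proof of Theorem \ref{thm:class} now gives \eqref{asym} with some parameters. The bound on $\log(\la_j/\la_j^*)$ shows that $J$ and $K$ are the prescribed ones, and that $\log L$ and $\log\ell$ have changed by at most $\eps'$. A time translation restores $\ell$ and does not affect $L$.
\end{proof}

\section{Rate of finite time blow-up}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm:bu}]
We first remove the outer part of the solution. Let $\chi$ be a smooth cut-off function equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Given $\eps$, take $R$ small and then $t_0>T_+-R/8$ close to $T_+$. Let $\tilde u$ be the solution with data $\chi(r/R)(u,u_t)(t_0)\in\cH$.

By finite speed of propagation, $\tilde u=u$ for $r<7R/8$. For $r>3R/8$, $\tilde u$ agrees with the solution with data $(\chi(r/R)-\chi(8r/R))(u,u_t)(t_0)$, which is small by \eqref{res}. So $\tilde u$ exists and is $\eps$-close to a tower on $[t_0,T_+)$, with $\bar\la=1$. Since $Z$ has compact support, the modulated scales do not depend on $(R,t_0)$ near $T_+$. Different choices of $(R,t_0)$ change $\beta_j$ by $O_R(\la_j^{D-2})$, which tends to zero.

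We apply Lemma \ref{ric} to $\tilde u$ with $b=0$. The function $H(T)=\int_{t_0}^Th^2$ satisfies $H\le C_0'+C_1(H')^{1/2}$, with $C_1$ independent of $\eps$. It is finite for $T<T_+$, and therefore $H(T)\le C_0'+C_1^2/(T_+-T)$. Averaging \eqref{r2} over end points in $[T,(T+T_+)/2]$, we get
\begin{equation}\label{fin}
\limsup_{T\to T_+}\,(T_+-T)\int_{t_0}^Th^2\ls1,\qquad\limsup_{T\to T_+}\,(T_+-T)\int_{t_0}^T(n^2+S^2)=o(1).
\end{equation}

Set $s=-\log(T_+-t)$, $\hat\beta_j=e^{-s}\beta_j$ and $\hat Q_j=e^{-2s}Q_j$. Define $e_j$ and $\tilde e_j$ by
\[
\partial_s\hat\beta_j=-\hat\beta_j-\hat\beta_j^2+\sigma_j\hat Q_j+e_j,\qquad\partial_s\log\la_j=\hat\beta_j+\tilde e_j .
\]
By Lemma \ref{mod} and \eqref{fin}, $\limsup_{s\to\infty}\int_s^{s+1}(|e_j|+|\tilde e_j|)=o(1)$. As in the proof of Proposition \ref{lim}, $\hat\beta_j$ and $\hat Q_j$ are bounded. A different choice of $(R,t_0)$ changes the integrals of $e_j$ and $\tilde e_j$ over intervals of length at most one by amounts tending to zero. Since $\eps$ is arbitrary, $e_j$ and $\tilde e_j$ are negligible.

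By Lemma \ref{ode}, $\hat\beta_1$ tends to $0$ or $-1$, and $\la_1\le e^{-s}$ excludes the limit $0$. If $\hat\beta_{j-1}\to-1$, then up to a negligible term
\[
\partial_s\log\hat Q_j=-2+(D-2)\hat\beta_j+D=(D-2)(\hat\beta_j+1).
\]
Lemma \ref{ode} with $\gamma=1$ and the bound $\la_j\le e^{-s}$ give $\hat\beta_j\to-1$. By induction, $s^{-1}\log\la_j\to-1$ for all $j$.
\end{proof}

\end{document}
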